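# Maximal functions, stopping times and atoms in noncommutative Hardy spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize noncommutative Hardy spaces below $p=2$ by maximal functions and by atoms. We prove two-sided Burkholder–Davis–Gundy inequalities, and show that the maximal space $\mathcal H_1^{\max}$ is contained in $\mathcal H_1$ for every filtration. We prove the atomic decomposition of $\mathsf h_p^c$ for $0<p<1$, left open by Chen, Randrianantoanina and Xu. We also obtain the Fefferman–Stein and Coifman–Latter theorems for operator-valued functions on $\mathbb R^d$. The main tool is a determinant estimate showing that Cuculescu's projections act as an efficient stopping time for an arbitrary sequence of operators.

## 1. Introduction

A classical Hardy space can be described by a square function, by a maximal function, or by atoms. Noncommutative Hardy spaces are defined by square functions [PX, M]. Below $p=2$, the other two descriptions have been available only in part.

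### Notation

Let $(\mathcal M,\tau)$ be a semifinite von Neumann algebra. Write $\|\cdot\|$ for the operator norm and $|x|^2=x^*x$. For a family $X\subset L_1(\mathcal M)+\mathcal M$, with $e$ ranging over projections, put
$$\mu_t(X)=\inf_{\tau(1-e)\le t}\ \sup_{x\in X}\|xe\|,\qquad D_X(\lambda)=\inf\Big\{\tau(1-e):\sup_{x\in X}\|xe\|\le\lambda\Big\},$$
$$\|X\|_{\Lambda_p}^p=\int_0^\infty\mu_t(X)^p\,dt=\int_0^\infty p\lambda^{p-1}D_X(\lambda)\,d\lambda .$$
Replacing $xe$ by $exe$ defines $D^{\rm s}_X$ and $\|X\|_{\Lambda_p^{\rm s}}$. These are the maximal quasi-norms studied by Cadilhac and Ricard [CR]. If $\mathcal M$ is commutative, both equal $\|\sup_{x\in X}|x|\|_p$. So does the Pisier–Junge norm
$$\|(x_n)\|_{L_p(\ell_\infty)}=\inf\{\|\alpha\|_{2p}\|\beta\|_{2p}:x_n=\alpha u_n\beta,\ \|u_n\|\le1\}.$$

In statements about martingales, $\tau$ is finite and $(\mathcal M_n)_{n\ge1}$ is a filtration with conditional expectations $\mathcal E_n$. We set $\mathcal E_0=\mathcal E_1$, $x_0=0$, $dx_n=x_n-x_{n-1}$, and
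$$S(x)=\Big(\sum_n|dx_n|^2\Big)^{1/2},\qquad s(x)=\Big(\sum_n\mathcal E_{n-1}|dx_n|^2\Big)^{1/2}.$$
The spaces $\mathcal H_p^c$ and $\mathsf h_p^c$ are the completions of the finite bounded martingales under $\|S(x)\|_p$ and $\|s(x)\|_p$. For $p<2$, $\|x\|_{\mathcal H_p}$ is the infimum of $\|S(y)\|_p+\|S(z)\|_p$ over martingale decompositions $x=y+z^*$. The filtration is *$K$-regular* if $a\le K\mathcal E_{n-1}a$ for all $n$ and all positive $a\in\mathcal M_n$.

### Previous results

*Maximal functions.* Junge [J] proved Doob's inequality in $L_p(\ell_\infty)$ for $p>1$. Junge and Xu [JX] showed that $\|x\|_{L_1(\ell_\infty)}\lesssim\|x\|_{\mathcal H_1}$ is false. The best substitutes are due to Hong, Junge and Parcet [HJP]. For $1\le p\le2$ they proved $\sup_\lambda\lambda^pD_x(\lambda)\lesssim\|S(x)\|_p^p$, together with strong bounds in asymmetric factorization norms. These results bound a maximal function by a square function. To my knowledge, no converse was known for $\mathcal H_1$, or for $\mathcal H_p^c$ with $p<2$.

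*Atoms.* Bekjan, Chen, Perrin and Yin [BCPY] obtained the atomic decomposition of $\mathsf h_1^c$ by duality. Chen, Randrianantoanina and Xu [CRX] made it constructive. For $p<1$ they obtained coefficients in $\ell_1$, and left open whether they can be taken in $\ell_p$.

*Euclidean spaces.* Mei [M] developed the operator-valued theory for $p\ge1$, including atoms at $p=1$. Xia, Xiong and Xu [XXX] gave general square function characterizations in that range.

### Main results

**Theorem A (Burkholder–Davis–Gundy).** *The following hold, with constants depending only on $p$ and, in (ii) and (iii), on $K$.*

*(i) For every filtration, every martingale $x$ and $1<p<2$, we have $\|S(x)\|_p\approx\|x\|_{\Lambda_p}$.*

*(ii) For $K$-regular filtrations, the same holds for all $0<p<2$.*

*(iii) For $K$-regular filtrations, finite bounded martingales and $0<p<2$, we have $\|x\|_{\mathcal H_p}\approx\|x\|_{\Lambda_p^{\rm s}}$.*

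In (i), the bound $\|x\|_{\Lambda_p}\lesssim\|S(x)\|_p$ is also accessible from [HJP] by interpolation. The new half is the converse.

**Theorem B (Davis).** *For every filtration and every finite bounded martingale $x$:*

*(i) $\|x\|_{\mathcal H_1}\le60\,\|x\|_{L_1(\ell_\infty)}$.*

*(ii) $\frac14\|x\|_*\le\|S(x)\|_1\le10\|x\|_*$, where*
$$\|x\|_*=\inf\Big\{\|a\|_1+\sum_n\|dz_n\|_1:\ a\ge0,\ (z_n)\text{ adapted},\ z_0=0,\ |x_n-z_n|^2\le a^2\ \ \forall n\Big\}.$$

In the commutative case $\|x\|_*=\|\sup_n|x_n|\|_1$. Section 7 shows that the correction $z$ is necessary, and that Theorem A(i) fails at both endpoints.

A *$(p,2)_c$-atom* is an $a\in L_2(\mathcal M)$ such that $\mathcal E_na=0$, $a=ae$ and $\|a\|_2\le\tau(e)^{1/2-1/p}$, for some $n\ge1$ and some projection $e\in\mathcal M_n$.

**Theorem C (atoms).** *Let $0<p\le1$, and let the filtration be arbitrary. Every $x\in\mathsf h_p^c$ is a sum $\sum_k\lambda_ka_k$, convergent in $\mathsf h_p^c$, in which each $a_k$ is a $(p,2)_c$-atom or lies in the unit ball of $L_p(\mathcal M_1)$. Moreover,*
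$$\|x\|_{\mathsf h_p^c}\le\inf\Big(\sum_k|\lambda_k|^p\Big)^{1/p}\le C_p\|x\|_{\mathsf h_p^c}.$$

Now let $\mathcal M$ be semifinite, $\mathcal N=L_\infty(\mathbb R^d)\bar\otimes\mathcal M$, and $f\in L_2(\mathcal N)$. Let $u(y,t)=P_t*f(y)$ be the Poisson integral. Mei's column area function is given by
$$S(f)^2=\iint 1_{B(y,t)}\otimes|\nabla u(y,t)|^2\,t^{1-d}\,dy\,dt .$$
Fix an integer $L>1+d/p$. Let $\mathcal F$ consist of the smooth functions supported in the unit ball whose derivatives of order at most $L$ are bounded by $1$. Put $\phi_t=t^{-d}\phi(\cdot/t)$. The radial, nontangential and grand maximal families are
$$\mathsf Rf=\{P_t*f\}_{t},\qquad \mathsf Nf=\{1_{B(y,t)}\otimes u(y,t)\}_{y,t},\qquad \mathsf Gf=\{1_{B(y,t)}\otimes\phi_t*f(y)\}_{y,t,\,\phi\in\mathcal F}.$$
A Euclidean *atom* is an $a\in L_2(\mathcal N)$ with vanishing moments of order at most $d(1/p-1)$ such that, for some cube $Q$ and some projection $e\in\mathcal M$ of finite trace,
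$$a=a(1_Q\otimes e),\qquad\|a\|_2\le(|Q|\tau(e))^{1/2-1/p}.$$

**Theorem D (Fefferman–Stein, Coifman–Latter).** *For $0<p<2$ and $f\in L_2(\mathcal N)$,*
$$\|S(f)\|_p\approx\|\mathsf Rf\|_{\Lambda_p}\approx\|\mathsf Nf\|_{\Lambda_p}\approx\|\mathsf Gf\|_{\Lambda_p}.$$
*For $p\le1$ these quantities are also equivalent to $\inf(\sum|\lambda_k|^p)^{1/p}$, taken over atomic expansions $f=\sum\lambda_ka_k$ converging for $\|S(\cdot)\|_p$. The constants depend only on $p,d,L$.*

For any sequence $X=(x_n)$, define its *stopping projections at level $\lambda$* by Cuculescu's rule [Cu]:
$$q_0=1,\qquad e_n=\chi_{(\lambda,\infty)}(|x_nq_{n-1}|),\qquad q_n=q_{n-1}-e_n,\qquad q_\infty=\bigwedge_nq_n .$$
Then $\|x_nq_n\|\le\lambda$, and $q_n$ belongs to the von Neumann algebra generated by $x_1,\dots,x_n$. Commutatively, $\tau(1-q_\infty)=D_X(\lambda)$. The following theorem replaces this identity.

**Theorem E (stopping).** *Put $\nu_X(\lambda)=2\int_{\lambda/7}^\infty D_X(s)\,\frac{ds}s$. For every sequence $X$ in $L_1(\mathcal M)+\mathcal M$,*
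$$\tau(1-q_\infty)\le\nu_X(\lambda),\qquad\sum_n\|x_ne_n\|_1\le\lambda\nu_X(\lambda)+\int_\lambda^\infty\nu_X(s)\,ds .$$

Its proof is modelled on the comparison of greedy algorithms with Kolmogorov widths by DeVore, Petrova and Wojtaszczyk [DPW].

## 2. The stopping theorem

### Elementary facts

For a single operator, $\mu_t$ and $D$ are the usual singular value and distribution functions [FK]. The *rank* of an operator is the trace of its support. By Fubini,
$$\nu_X(\lambda)=2\int_0^\infty\log^+\frac{7\mu_t(X)}{\lambda}\,dt\ \ge\ D_X(\lambda).$$
For $\nu=\nu_X$ define
$$\nu^\flat(\lambda)=\lambda^{-2}\int_0^\lambda2s\,\nu(s)\,ds\ \ge\nu(\lambda),\qquad\nu^\sharp(\lambda)=\lambda^{-1}\int_\lambda^\infty\nu(s)\,ds .$$
With $I_p(h)=\int_0^\infty p\lambda^{p-1}h(\lambda)\,d\lambda$, Fubini also gives
$$I_p(\nu)=\frac{2\cdot7^p}p\|X\|_{\Lambda_p}^p,\qquad I_p(\nu^\flat)=\frac{2I_p(\nu)}{2-p}\ \ (p<2),\qquad I_p(\nu^\sharp)=\frac{I_p(\nu)}{p-1}\ \ (p>1).\tag{2.1}$$

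We use four further facts.

**(F1)** For a fixed projection $e$, the set $\{y:\|ye\|\le\lambda\}$ is absolutely convex and closed in measure. It contains $y'$ whenever $|y'|^2$ is majorized by an average of $|y|^2$ over its members. It is stable under *patching*, that is, under sums $\sum c_iy_i$ with orthogonal central projections $c_i$. Hence these operations do not increase $D_X$.

**(F2)** Taking meets of projections gives $D_{X+Y}(\lambda+\lambda')\le D_X(\lambda)+D_Y(\lambda')$. Likewise, if $Xq=Yq$ elementwise for a projection $q$, then $D_X(\lambda)\le\tau(1-q)+D_Y(\lambda)$. In particular, for one operator,
$$D_x(\lambda)\le\tau(1-q)+\lambda^{-2}\|xq\|_2^2.$$

**(F3)** If $x\in X$, $q$ is a projection and $\|xq\|\le\lambda$, then
$$\|xq\|_2^2\le\int_0^\lambda2sD_X(s)\,ds\le\lambda^2\nu_X^\flat(\lambda).$$

**(F4)** Suppose every finite subfamily of $X$ is a limit in measure of finite families $Y$ with $D_Y(\lambda)\le\beta$. Then $D_X(3\lambda)\le2\beta$.

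To prove (F4), note that (F2) gives $D_F(3\lambda/2)\le\beta$ for finite $F\subset X$. A weak\* cluster point $a$ of nearly optimal projections satisfies $0\le a\le1$, $\tau(1-a)\le\beta$, and $\|xa\|\le3\lambda/2$ for all $x\in X$. Take $e=\chi_{[1/2,1]}(a)$.

### Determinants

For $\tau(e)<\infty$ and $T\in L_1(e\mathcal Me)$, let
$$\mathcal L_e(T)=\int_0^{\tau(e)}\log\mu_t(T)\,dt$$
be the logarithm of the unnormalized Fuglede–Kadison determinant. We use three known properties.

* **(D1)** If $T$ is block triangular for a finite decomposition $e=\sum e_n$, then $\mathcal L_e(T)=\sum\mathcal L_{e_n}(e_nTe_n)$ [HS, Proposition 2.24].
* **(D2)** For bounded $T,T'$, we have $\int_0^m\log\mu_t(TT')\,dt\le\int_0^m\log\big(\mu_t(T)\mu_t(T')\big)\,dt$ [FK, Theorem 4.2].
* **(D3)** If $F:\mathbb C\to e\mathcal Me$ is holomorphic, then $\mathcal L_e(F(z))$ is subharmonic or identically $-\infty$ [Br, §3].

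**Lemma 2.1.** *Let $x_1,\dots,x_N\in X$. Let $e_n$ be orthogonal projections of finite trace, and let $v_n=e_nv_n$ be contractions. Suppose that*
$$v_nx_ne_k=0\quad(k>n),\qquad\mathcal L_{e_n}(v_nx_ne_n)\ge\tau(e_n)\log\lambda .$$
*Then $m:=\sum\tau(e_n)\le\nu_X(\lambda)$.*

*Proof.* Put $e=\sum e_n$ and $T=\sum v_nx_n$. The operator $Te=eTe$ is block triangular, so (D1) gives
$$m\log\lambda\le\int_0^m\log\mu_t(T)\,dt.\tag{2.2}$$
Let $f$ be a projection with $\tau(1-f)\le t/2$ and $\|xf\|\le a$ for all $x\in X$. The summands of $T$ have orthogonal left supports. Hence
$$\|Tf\|_2^2=\sum_n\|e_nv_nx_nf\|_2^2\le a^2m.$$
It follows that $\mu_t(T)\le\mu_{t/2}(Tf)\le a\sqrt{2m/t}$. Optimizing over $f$ gives $\mu_t(T)\le\sqrt{2m/t}\,\mu_{t/2}(X)$.

Insert this in (2.2) and use $\int_0^m\log(m/t)\,dt=m$. We obtain
$$m\le\int_0^m\log\frac{\sqrt2\exp(3/2)\,\mu_{t/2}(X)}\lambda\,dt\le\nu_X(\lambda),$$
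because $\sqrt2\exp(3/2)<7$. ∎

*Proof of Theorem E.* Fix $s\ge\lambda$ with $\nu_X(s)<\infty$. Write the polar decomposition $x_nq_{n-1}=u_n|x_nq_{n-1}|$, and put
$$e_n^s=\chi_{(s,\infty)}(|x_nq_{n-1}|)\le e_n,\qquad v_n=e_n^su_n^*.$$
Then $\tau(e_n^s)\le D_X(s)<\infty$ and $v_nx_nq_{n-1}=e_n^s|x_nq_{n-1}|$. Lemma 2.1 therefore applies at level $s$ and gives $\sum_n\tau(e_n^s)\le\nu_X(s)$.

The case $s=\lambda$ is the first assertion. The second follows from $\|x_ne_n\|_1=\lambda\tau(e_n)+\int_\lambda^\infty\tau(e_n^s)\,ds$. ∎

## 3. Atomic decomposition

We begin with summation by parts. Let $\sigma_n^2=\sum_{k\le n}|b_k|^2$, and let $r_n$ be decreasing projections with $\|\sigma_nr_n\|\le\lambda$. Writing $r_k=r_N+\sum_{k\le n<N}(r_n-r_{n+1})$ gives
$$\begin{aligned}\sum_{n\le N}\|b_nr_n\|_2^2&=\|\sigma_Nr_N\|_2^2+\sum_{n<N}\|\sigma_n(r_n-r_{n+1})\|_2^2\\&\le\|\sigma_Nr_N\|_2^2+\lambda^2\tau(r_1-r_N).\end{aligned}\tag{3.1}$$

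Suppose $\sigma=\sigma_\infty\in L_2\cap L_p$; here the trace may be semifinite. Let $q_n^{(i)}$ be the stopping projections of $(\sigma_n)$ at level $2^i$. As in [R], we nest the levels by setting
$$\Pi_n^j=\bigwedge_{i\ge j}q_n^{(i)},\qquad\delta_n^j=\Pi_n^{j+1}-\Pi_n^j,\qquad\pi_k^j=\Pi_{k-1}^j-\Pi_k^j .$$
Put $m_j=\tau(1-\Pi_\infty^j)=\sum_k\tau(\pi_k^j)$. Note that
$$\delta_n^j\le1-\Pi_n^j=\sum_{k\le n}\pi_k^j.\tag{3.2}$$

**Lemma 3.1.** *We have*

*(a) $\sum_j2^{jp}m_j\le C_p\|\sigma\|_p^p$;*

*(b) $\sum_n\|b_n\delta_n^j\|_2^2\le4^{j+1}m_j$;*

*(c) $\sum_n\|b_n(1-\sum_{|j|\le J}\delta_n^j)\|_2^2\to0$ as $J\to\infty$.*

*Proof.* (a) Since $\sigma_n^2\le\sigma^2$, Theorem E gives $m_j\le\sum_{i\ge j}\nu_\sigma(2^i)$. Sum over $j$ and use (2.1).

(b) The projections $r_n=\Pi_n^{j+1}-\Pi_\infty^j$ decrease, dominate $\delta_n^j$, and have trace at most $m_j$. They satisfy $\|\sigma_nr_n\|\le2^{j+1}$. So the right side of (3.1) is at most $4^{j+1}\tau(r_1)$.

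(c) We have $1-\sum_{|j|\le J}\delta_n^j=(1-\Pi_n^{J+1})+\Pi_n^{-J}$. Here $\tau(1-\Pi_n^{J+1})\to0$ and $\|b_n\Pi_n^{-J}\|\le2^{-J}$. Since $b_n\in L_2$, each term of the sum tends to zero. Apply dominated convergence. ∎

*Proof of Theorem C.* Atoms have $\mathsf h_p^c$ quasi-norm at most $1$, and $\|\cdot\|_{\mathsf h_p^c}^p$ is subadditive [CRX, J]. This gives the first inequality, and unconditional convergence of atomic series with coefficients in $\ell_p$.

For the converse, every element of $\mathsf h_p^c$ is a rapidly convergent series of finite bounded martingales. The term $x_1$ can be split off. So we may assume that $x\in L_2$ and $x_1=0$.

Apply Lemma 3.1 to $b_n=(\mathcal E_{n-1}|dx_n|^2)^{1/2}$. Then $\pi_1^j=0$, and $\delta_n^j,\pi_n^j\in\mathcal M_{n-1}$ for $n\ge2$. Put $x^j=\sum_ndx_n\delta_n^j$. Since $\|dx_nc\|_2=\|b_nc\|_2$ for $c\in\mathcal M_{n-1}$, the lemma gives
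$$x=\sum_jx^j\ \text{ in }L_2,\qquad\|x^j\|_2^2\le4^{j+1}m_j.$$
By (3.2), $x^j=\sum_kx^j\pi_k^j$ and $x^j\pi_k^j=\sum_{n\ge k}dx_n\delta_n^j\pi_k^j$. Thus $\mathcal E_{k-1}(x^j\pi_k^j)=0$. So $x^j\pi_k^j$ is an atom multiplied by
$$\lambda_{jk}=\|x^j\pi_k^j\|_2\,\tau(\pi_k^j)^{1/p-1/2}.$$
By Hölder's inequality,
$$\sum_{j,k}\lambda_{jk}^p\le\sum_j\|x^j\|_2^p\,m_j^{1-p/2}\le\sum_j2^{(j+1)p}m_j\le C_p\|s(x)\|_p^p.\tag{3.3}$$
Finally, $L_2$ convergence implies $\mathsf h_p^c$ convergence because $\tau$ is finite. ∎

## 4. Proof of Theorem A

For a martingale $y$, and for any sequence $z$ with $z_0=0$,
$$D_y(\lambda)\le\lambda^{-2}\sum\|dy_n\|_2^2,\qquad D_z(\lambda)\le\lambda^{-1}\sum\|dz_n\|_1.\tag{4.1}$$
Indeed, the stopping projections of $y$ satisfy $\lambda^2\tau(e_n)\le\|y_ne_n\|_2^2\le\|y_Ne_n\|_2^2$ for $n\le N$. Those of $z$ satisfy
$$\lambda\tau(e_n)\le\|z_nq_{n-1}\|_1-\|z_nq_n\|_1\le\|dz_n\|_1+\|z_{n-1}q_{n-1}\|_1-\|z_nq_n\|_1 .$$
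Summing over $n$ proves (4.1).

Write $S=S(x)$, and $S_n$ for its partial square functions. Below, $\nu,\nu^\flat,\nu^\sharp$ are evaluated at $\lambda$.

### Part (i)

Stop $(x_n)$ at level $\lambda$, and let $\nu=\nu_x$. Put $\langle a,b\rangle=\operatorname{Re}\tau(a^*b)$. The martingale property gives
$$\langle x_{n-1}q_n,x_n\rangle=\|x_{n-1}q_{n-1}\|_2^2-\langle x_{n-1}e_n,x_ne_n\rangle.$$
Expanding the square and using $\|x_{n-1}e_n\|\le\lambda$, we get
$$\|dx_nq_n\|_2^2\le\|x_nq_n\|_2^2-\|x_{n-1}q_{n-1}\|_2^2+2\lambda\|x_ne_n\|_1 .$$
By (F3) and Theorem E, $\|S_Nq_N\|_2^2\le\lambda^2(\nu^\flat+2\nu+2\nu^\sharp)$. Then (F2) gives $D_{S_N}(\lambda)\le4\nu^\flat+2\nu^\sharp$. Now (2.1) yields $\|S\|_p\lesssim\|x\|_{\Lambda_p}$.

Conversely, stop $(S_n)$, and let $\nu=\nu_S$. Set $dz_1=0$ and
$$dz_n=\mathcal E_{n-1}(dx_nq_n)=-\mathcal E_{n-1}(dx_ne_n)\quad(n\ge2),\qquad dy_n=dx_nq_n-dz_n .$$
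Then $y$ is a martingale and $x_nq_\infty=(y_n+z_n)q_\infty$. By (3.1), (F3) and Theorem E,
$$\sum\|dy_n\|_2^2\le2\lambda^2\nu^\flat,\qquad\sum\|dz_n\|_1\le\sum\|S_ne_n\|_1\le\lambda(\nu+\nu^\sharp).$$
Hence $D_x(2\lambda)\le4\nu^\flat+\nu^\sharp$ by (4.1) and (F2). Apply (2.1). ∎

### Part (ii)

Let $e\in\mathcal M_n$ be a projection and $a=\mathcal E_{n-1}e$. Since $e\le Ka$, the support of $a$ dominates $e$. Also,
$$\tau(\operatorname{supp}a)=\lim_{\varepsilon\to0}\tau\big(e(a+\varepsilon)^{-1}\big)\le\lim_{\varepsilon\to0}\tau\big(e(e/K+\varepsilon)^{-1}\big)=K\tau(e).$$
Given adapted decreasing projections $q_n=1-\sum_{k\le n}e_k$, put $r_n=1-\bigvee_{k\le n}\operatorname{supp}\mathcal E_{k-1}e_k$. These projections decrease and satisfy
$$r_n\le q_n,\qquad r_n=\mathcal E_{n-1}r_n,\qquad\tau(1-r_\infty)\le K\tau(1-q_\infty).\tag{4.2}$$

First stop $(x_n)$. Since $x_{n-1}r_n=\mathcal E_{n-1}(x_nr_n)$ for $n\ge2$,
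$$\sum_{n\le N}\|dx_nr_n\|_2^2=\|x_Nr_N\|_2^2+\sum_{n<N}\|x_n(r_n-r_{n+1})\|_2^2\le(K+1)\lambda^2\nu_x^\flat .$$
Thus $D_{S_N}(\lambda)\le(2K+1)\nu_x^\flat$.

Next stop $(S_n)$. The martingale with differences $dy_n=dx_nr_n$ satisfies $y_nr_\infty=x_nr_\infty$. By (3.1), (4.1) and (F2), $D_x(\lambda)\le(2K+1)\nu_S^\flat$.

By (2.1), both estimates can be integrated for every $0<p<2$. ∎

### Part (iii)

If $x=y+z^*$, then $D^{\rm s}_x(2\lambda)\le D_y(\lambda)+D_z(\lambda)$. So (ii) gives $\|x\|_{\Lambda_p^{\rm s}}\lesssim\|x\|_{\mathcal H_p}$. For the converse we may assume that $x$ is self-adjoint. We need a two-sided stopping theorem.

**Lemma 4.1.** *Let $(x_n)_{n\le N}$ be bounded and self-adjoint. Put $q_0=1$,*
$$e_n^\pm=\chi_{(6\lambda,\infty)}(\pm q_{n-1}x_nq_{n-1}),\qquad q_n=q_{n-1}-e_n^+-e_n^-.$$
*Then $\|q_nx_nq_n\|\le6\lambda$ and $\tau(1-q_N)\le C\sum_{i\ge0}(i+1)D_x^{\rm s}(2^i\lambda)$.*

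*Proof.* The first assertion is immediate. For the second, we build a diagonal majorant as in [CR]. Take projections $f_i'$, equal to $1$ for large $i$, with $\|f_i'x_nf_i'\|\le2^i\lambda$ for all $n$. Put
$$f_j=\bigwedge_{i\ge j}f_i',\qquad f_{-1}=0,\qquad g_j=f_j-f_{j-1},\qquad G=\sum_{j\ge0}8^jg_j\ge1.$$
For every vector $\xi$,
$$|(x_n\xi,\xi)|\le\lambda\Big(\sum_j2^j\|g_j\xi\|\Big)^2\le2\lambda(G\xi,\xi).$$
Therefore $G\ge\frac34+\frac{x_n}{8\lambda}$.

Compress this inequality to $q'=q_n+e_n^+$. The right side becomes block diagonal, positive on $q_n$, and at least $\frac32$ on $e_n^+$. So $q'Gq'\ge\frac32e_n^+$. Hence there is a contraction $v_n=e_n^+v_n$ with
$$v_nG^{1/2}q'=\sqrt{3/2}\,e_n^+.$$
Let $V=\sum v_n$ and $m=\sum\tau(e_n^+)$. By (D1), as in (2.2), followed by (D2),
$$\tfrac m2\log\tfrac32\le\int_0^m\log\mu_t(VG^{1/2})\,dt\le\int_0^m\log\mu_t(V)\,dt+\tfrac12\tau(\log G).$$
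The last integral is at most $0$ by Jensen's inequality, since $\|V\|_2^2\le m$. Moreover,
$$\tau(\log G)\le\log8\sum_i(i+1)\tau(1-f_i').$$
Optimize the $f_i'$, and argue in the same way for $e_n^-$. ∎

Apply the lemma with $6\lambda=2^i$, for each $i\in\mathbb Z$. Pass to the projections $r_n^{(i)}$ of (4.2), and set
$$\Pi_n^j=\bigwedge_{i\ge j}r_n^{(i)},\qquad\delta_n^j=\Pi_n^{j+1}-\Pi_n^j,\qquad m_j=\tau(1-\Pi_N^j).$$
Then $\|\Pi_n^jx_n\Pi_n^j\|\le2^j$, $\Pi_n^j=1$ for large $j$, and $\sum2^{jp}m_j\lesssim\|x\|_{\Lambda_p^{\rm s}}^p$.

We use the triangular splitting of [R]:
$$dy_n=\sum_j\big(\Pi_n^j+\tfrac12\delta_n^j\big)\,dx_n\,\delta_n^j .$$
The series converges in norm and defines martingale differences. Telescoping gives $dy_n+dy_n^*=dx_n$. Orthogonality of the $\delta_n^i$ gives $\|dy_n\Pi_n^j\|_2\le\|\Pi_n^jdx_n\Pi_n^j\|_2$.

Fix $j$ and omit it from the projections. By predictability,
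$$\sum_n\|\Pi_ndx_n\Pi_n\|_2^2=\|\Pi_Nx_N\Pi_N\|_2^2+\sum_{n<N}\big(\|\Pi_nx_n\Pi_n\|_2^2-\|\Pi_{n+1}x_n\Pi_{n+1}\|_2^2\big).$$
The last sum is at most $2\cdot4^jm_j$. Also $D_{x_N}\le2D_x^{\rm s}$, because $x_N-ex_Ne$ has rank at most $2\tau(1-e)$. So (F2) gives
$$D_{S(y)}(2^j)\le3m_j+4^{-j}\int_0^{2^j}4sD_x^{\rm s}(s)\,ds .$$
Multiply by $2^{jp}$ and sum to get $\|S(y)\|_p\lesssim\|x\|_{\Lambda_p^{\rm s}}$. ∎

## 5. Proof of Theorem B

The next lemma replaces the classical running maximum.

**Lemma 5.1.** *Let $k\in\{1,2\}$, $\varepsilon>0$ and $0\le a\in L_1(\mathcal M)$. Let $(y_n)_{n\le N}$ be bounded and adapted, with $-a^k\le y_n\le a^k$. Then there are positive $a_n\in L_1(\mathcal M_n)$, with $a_0=\varepsilon$ and $(a_n^{k+1})$ increasing, such that*
$$-a_n^k\le y_n\le a_n^k,\qquad\tau(a_N)\le5\tau(a+\varepsilon).$$

*Proof.* For $\varepsilon\le b\in L_1$, put $c=(b^{k+1}+a^{k+1})^{1/(k+1)}$. Call $b$ *admissible* if
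$$\Psi(b):=\tau(c)-\tfrac45\tau(b)\le\tau(a+\varepsilon).$$
Since $c\ge b$, admissibility implies $\tau(b)\le5\tau(a+\varepsilon)$. The element $a_0$ is admissible.

Order the admissible elements by comparing their $(k+1)$-th powers. By monotone convergence and Zorn's lemma, there is a maximal admissible $b\in L_1(\mathcal M_n)$ above $a_{n-1}$. We claim that $a_n=b$ works.

Otherwise $T=b^{-k/2}y_nb^{-k/2}$ has norm $m>1$. After changing the sign of $y_n$ if necessary, $e=\chi_{(0.9m,\,m]}(T)$ is nonzero. Put $h=b^{k/2}eb^{k/2}$. It is bounded, because $Tb^{k/2}=b^{-k/2}y_n$ is bounded. So $h\in\mathcal M_n$.

From $1.9\,e\le1+T/m$ and the operator concavity of $t^{k/(k+1)}$,
$$1.9\,h\le b^k+y_n/m\le b^k+a^k\le\sqrt2\,c^k .$$
Thus $c^{-k/2}hc^{-k/2}$ has norm at most $\frac34$, and its rank is $\tau(e)$. On the other hand, $\tau(b^{-k}h)=\tau(e)$.

Let $b_t=(b^{k+1}+th)^{1/(k+1)}$. Since $h$ is bounded and $b,c\ge\varepsilon$, we may differentiate under the trace:
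$$(k+1)\frac d{dt}\Psi(b_t)\Big|_{t=0^+}=\tau(c^{-k}h)-\tfrac45\tau(b^{-k}h)\le\big(\tfrac34-\tfrac45\big)\tau(e)<0 .$$
So $b_t$ is admissible for small $t>0$. This contradicts maximality. ∎

By operator monotonicity, $a_n$ and $a_n^k$ also increase. Write $A=\tau(a_N)$. Hölder's inequality gives
$$\Big\|\Big(\sum|h_n|^2\Big)^{1/2}\Big\|_1\le A^{1/2}\Big(\sum\|h_na_N^{-1/2}\|_2^2\Big)^{1/2}.\tag{5.1}$$
The telescoping arguments below are in the spirit of the pathwise inequalities of [BS].

### Part (i)

If $x_n=\alpha u_n\beta$ with contractions $u_n$, then $\pm\operatorname{Re}x_n$ and $\pm\operatorname{Im}x_n$ are at most $(\alpha\alpha^*+\beta^*\beta)/2$. So it suffices to prove $\|x\|_{\mathcal H_1}\le30\tau(a)$ when $-a\le x_n\le a$.

Take $a_n$ from Lemma 5.1 with $k=1$, and define
$$\mathcal R_n(h)=\int_0^\infty\exp(-ta_n)\,h\,\exp(-ta_n)\,dt,\qquad Q_n(h)=\tau(h\,\mathcal R_nh).$$
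Then $a_n\mathcal R_n(h)+\mathcal R_n(h)a_n=h$. If $-a_n\le h\le a_n$, then $\|\mathcal R_nh\|\le\frac12$. Consequently the operators
$$u_n=\mathcal R_nx_n,\qquad\xi_n=\mathcal R_ndx_n,\qquad g_n=\mathcal R_n(2x_n-x_{n-1})$$
have norms at most $\frac12$, $1$ and $\frac32$.

Substitute $x_{n-1}=(a_n-da_n)u_{n-1}+u_{n-1}(a_n-da_n)$ to obtain
$$\begin{aligned}Q_n(x_n)-Q_n(dx_n)&=\tau(x_{n-1}g_n)\\&=\tau\big(u_{n-1}(2x_n-x_{n-1})\big)-\tau\big((da_n\,u_{n-1}+u_{n-1}\,da_n)g_n\big).\end{aligned}$$
The first term equals $Q_{n-1}(x_{n-1})$ by the martingale property. The second has modulus at most $\frac32\tau(da_n)$. Since $Q_N(x_N)\le A/2$, summation gives
$$2\sum\|\xi_na_n^{1/2}\|_2^2=\sum Q_n(dx_n)\le2A .$$

Set $dy_1=\xi_1a_1$ and $dy_n=\xi_na_n-\mathcal E_{n-1}(\xi_na_n)$ for $n\ge2$. Then $x=y+y^*$. Split $a_n=a_{n-1}+da_n$ in these formulas. The terms containing $da_n$ have total $L_1$ norm at most $2A$. The others contribute at most $A$ to $\|S(y)\|_1$ by (5.1), because
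$$\|(\xi_n-\mathcal E_{n-1}\xi_n)a_{n-1}a_N^{-1/2}\|_2\le\|\xi_na_{n-1}^{1/2}\|_2\le\|\xi_na_n^{1/2}\|_2 .$$
Thus $\|x\|_{\mathcal H_1}\le6A$. Let $\varepsilon\to0$. ∎

### Part (ii)

Suppose $a_n\ge\varepsilon$ is adapted and $a_n^2$ increases. Let $w_n=u_na_n$ be bounded and adapted, with $\|u_n\|\le1$ and $w_0=0$. Put $\|h\|_{(n)}=\|ha_n^{-1/2}\|_2$. Since $w_{n-1}a_n^{-1}=u_{n-1}-u_{n-1}\,da_n\,a_n^{-1}$, every bounded $h$ satisfies
$$\begin{aligned}\|w_{n-1}+h\|_{(n)}^2-\|w_{n-1}\|_{(n-1)}^2={}&\|h\|_{(n)}^2+2\langle u_{n-1},h\rangle\\&-\langle u_{n-1}da_n,(w_{n-1}+2h)a_n^{-1}\rangle.\end{aligned}\tag{5.2}$$
In both applications below, $\|(w_{n-1}+2h)a_n^{-1}\|\le3$. So the last term has modulus at most $3\tau(da_n)$.

*The bound on $\|S(x)\|_1$.* Let $w=x-z$ satisfy $|w_n|^2\le a^2$, and put $V=\sum\|dz_n\|_1$. Multiplying $w_n$ on the left by a spectral projection of $|w_n^*|$, we may assume it is bounded. This changes $V$ arbitrarily little.

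Apply Lemma 5.1 to $|w_n|^2$ with $k=2$, and use (5.2) with $h=dw_n$. We have $\langle u_{n-1},dw_n\rangle=-\langle u_{n-1},dz_n\rangle$ and $\|w_N\|_{(N)}^2\le A$. Hence $\sum\|dw_n\|_{(n)}^2\le4A+2V$. By (5.1),
$$\|S(x)\|_1\le\sqrt{A(4A+2V)}+V\le10\tau(a+\varepsilon)+\tfrac32V .$$

*The bound on $\|x\|_*$.* Take $a_n=(\varepsilon^2+S_n^2)^{1/2}$. We use a projection scheme like that of adaptive gradient methods [DHS]. Let $w_n$ be the point of the closed convex set $\{ua_n:u\in\mathcal M_n,\ \|u\|\le1\}$ nearest to $w_{n-1}+dx_n$ in the Hilbert norm $\|\cdot\|_{(n)}$. Put $z=x-w$.

The variational inequality for nearest points says that $\langle dz_n,u_n\rangle=\|dz_n\|_1$. Therefore
$$\|w_{n-1}+dx_n\|_{(n)}^2\ge\|w_n\|_{(n)}^2+2\|dz_n\|_1 .$$
Also $\langle u_{n-1},dx_n\rangle=0$, and
$$\|dx_n\|_{(n)}^2=2\tau(da_n)-\tau(da_n\,a_n^{-1}da_n)\le2\tau(da_n).$$
Summing (5.2) with $h=dx_n$ gives $2\sum\|dz_n\|_1\le5\tau(a_N)$. Since $|w_n|^2\le a_N^2$, we get $\|x\|_*\le\frac72\tau(a_N)$.

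Let $\varepsilon\to0$ in both bounds. ∎

## 6. Proof of Theorem D

### 6.1. Stopping on cubes

Cubes $Q,R,I$ are dyadic. We write $\ell_Q$ for the side length and $\alpha Q$ for the concentric dilate.

Let $X$ be a finite family of operators $1_Q\otimes a$, listed by decreasing side length. Stop it at level $\lambda$. At each step the current projection is constant on the cube being treated. We obtain projections $e_Q\in\mathcal M$ such that $q_Q=1-\sum_{R\supseteq Q}e_R$ is a projection and
$$\|aq_Q\|\le\lambda\quad(1_Q\otimes a\in X),\qquad\sum_Q|Q|\tau(e_Q)\le\nu_X(\lambda).\tag{6.1}$$
For $\alpha\ge1$ put $q^{[\alpha]}=1-\bigvee_R1_{\alpha R}\otimes e_R$. Since $Q\subseteq R$ implies $\alpha Q\subseteq\alpha R$,
$$1_{\alpha Q}\,q^{[\alpha]}\le1_{\alpha Q}\otimes q_Q,\qquad\tau_{\mathcal N}(1-q^{[\alpha]})\le\alpha^d\sum_R|R|\tau(e_R).\tag{6.2}$$
Let $X^\alpha=\{1_{\alpha Q}\otimes a:1_Q\otimes a\in X\}$. By (F4), even for infinite $X$ we have the change of aperture estimate
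$$D_{X^\alpha}(3\lambda)\le2\alpha^d\nu_X(\lambda).\tag{6.3}$$

We also need a form of the Hardy–Littlewood inequality of [M]:
$$D_{\mathsf Gh}(\lambda)\lesssim\lambda^{-2}\|h\|_2^2.\tag{6.4}$$
To prove it, stop finitely many of the operators $1_Q\otimes(|Q|^{-1}\int_Q|h|^2)^{1/2}$. Then $\lambda^2|Q|\tau(e_Q)\le\|h(1_Q\otimes e_Q)\|_2^2$, and these terms sum to at most $\|h\|_2^2$. Next,
$$|\phi_t*h(y)|^2\lesssim\sum_Q|Q|^{-1}\int_Q|h|^2,$$
where the sum is over the at most $2^d$ cubes with $2t\le\ell_Q<4t$ that meet $B(y,t)$. Each of these satisfies $B(y,t)\subset3Q$. Now use $q^{[3]}$ and (F4).

Put $\kappa=4\sqrt d$ and
$$W_Q=Q\times[\kappa\ell_Q,2\kappa\ell_Q),\qquad W_Q^*=2Q\times(\kappa\ell_Q/2,4\kappa\ell_Q).$$
The $W_Q$ partition the half-space. For $(y,t)\in W_Q^*$ we have $Q\subset B(y,t)\subset AQ$, where $A=2+8\kappa$. Define
$$b_Q^2=\frac1{|Q|}\iint_{W_Q}|\nabla u|^2\,t\,dy\,dt,\qquad\sigma^2=\sum_Q1_Q\otimes b_Q^2 .$$
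Then
$$\sigma^2\lesssim S(f)^2\lesssim\sum_Q1_{AQ}\otimes b_Q^2.\tag{6.5}$$

Patching and continuity give $\|\mathsf Rf\|_{\Lambda_p}\le\|\mathsf Nf\|_{\Lambda_p}$. A dyadic partition of unity gives $P_1=C\sum_{k\ge0}2^{-k}(\phi^k)_{2^k}$ with $\phi^k\in\mathcal F$. So (F1) yields $D_{\mathsf Nf}(C\lambda)\le D_{\mathsf Gf}(\lambda)$. The next three subsections complete the equivalences.

### 6.2. The bound $\|S(f)\|_p\lesssim\|\mathsf Nf\|_{\Lambda_p}$

We use Green's formula, as in [FS]. Let $\nu=\nu_{\mathsf Nf}$, and let $a_Q^2$ be the average of $|u|^2$ over $W_Q^*$. By (F1), the family $\{1_Q\otimes a_Q\}$ has distribution function at most $D_{\mathsf Nf}$.

Stop this family over $\mathcal D_n=\{Q:2^{-n}\le\ell_Q\le2^n\}$. The construction is independent in different cubes of side $2^n$. So (6.1) holds by exhaustion.

Take a smooth partition of unity $\theta_Q\ge0$, with $\theta_Q$ compactly supported in $W_Q^*$, $\theta_Q\gtrsim1$ on $W_Q$, and $|\Delta(t\theta_Q)|\lesssim1/\ell_Q$. Since $\Delta|u|^2=2|\nabla u|^2$,
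$$\sum_{Q\in\mathcal D_n}|Q|\,\|b_Qq_Q\|_2^2\lesssim\sum_{Q\in\mathcal D_n}\sum_R\tau(B_{Q,R}\,q_Q),\qquad B_{Q,R}=\iint_{W_R}\Delta(t\theta_Q)|u|^2 .$$
The sum converges absolutely because $f\in L_2$.

Write $Q\sim R$ if $W_Q^*$ meets $W_R^*$. Only such pairs contribute. Since $\Delta t=0$, we have $\sum_{\text{all }Q}B_{Q,R}=0$. Splitting $\Delta(t\theta_Q)$ by sign gives $B_{Q,R}=B_+-B_-$, where
$$0\le B_\pm\lesssim|Q|a_Q^2\qquad\text{and}\qquad B_\pm\lesssim|Q|a_R^2 .$$

Call $R$ *interior* if every $Q\sim R$ belongs to $\mathcal D_n$. Terms with non-interior $R$ involve only a bounded number of generations of $Q$. By patching and (F3), each generation contributes at most
$$C\sum_{\ell_Q=\ell}|Q|\,\|a_Qq_Q\|_2^2\le C\lambda^2\nu^\flat(\lambda).$$

For interior $R$, the cancellation lets us replace $q_Q$ by $q_Q-q_R$. The operator $B_\pm^{1/2}(q_Q-q_R)B_\pm^{1/2}$ has norm $O(\lambda^2|Q|)$. Its rank is at most $\sum\tau(e_I)$, summed over the cubes $I$ containing exactly one of $Q,R$. Its trace is bounded by the product of these two quantities.

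Fix $I$. If $Q\sim R$ and $I$ contains exactly one of them, then $\ell_Q\lesssim\ell_I$ and $Q$ lies within distance $C\ell_Q$ of $\partial I$. So the sum of $|Q|$ over these pairs is $O(|I|)$. By (6.1), the interior terms total $O(\lambda^2\nu(\lambda))$.

We have proved
$$\sum_{Q\in\mathcal D_n}|Q|\,\|b_Qq_Q\|_2^2\lesssim\lambda^2\nu^\flat(\lambda).$$
Put $T_n^2=\sum_{Q\in\mathcal D_n}1_{AQ}\otimes b_Q^2$. Applying (F2) with $q^{[A]}$ gives $D_{T_n}(\lambda)\lesssim\nu^\flat(\lambda)$. Integrate using (2.1), let $n\to\infty$, and use (6.5). ∎

### 6.3. The bound $\|\mathsf Gf\|_{\Lambda_p}\lesssim\|S(f)\|_p$

Choose a smooth radial $\psi$, supported in the unit ball and with vanishing moments up to order $L$. Choose it so that Calderón's reproducing formula holds in $L_2$:
$$f=\sum_Qf_Q,\qquad f_Q=\iint_{W_Q}\psi_t(\cdot-y)\,\partial_tu(y,t)\,dy\,dt .$$
Each $f_Q$ is supported in $AQ$ and has the same vanishing moments. Cauchy–Schwarz gives $|f_Q(x)|^2\lesssim b_Q^2$. Plancherel's theorem and duality give, for contractions $c_Q\in\mathcal M$,
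$$\Big\|\sum f_Qc_Q\Big\|_2^2\lesssim\sum|Q|\,\|b_Qc_Q\|_2^2.\tag{6.6}$$

Let $\phi\in\mathcal F$ and $A'=A+8$, and suppose $\phi_t*f_Q(y)\ne0$. If $\ell_Q>t$, then $B(y,t)\subset A'Q$. If $2^{-k-1}t<\ell_Q\le2^{-k}t$ with $k\ge0$, then $B(y,t)\subset2^kA'Q$. In the latter case there are $O(2^{kd})$ such cubes, and Taylor's formula gives
$$|\phi_t*f_Q(y)|^2\lesssim4^{-k(d+L)}b_Q^2.\tag{6.7}$$

Fix a finite set $\mathcal Q=\{Q_1,Q_2,\dots\}$, listed by decreasing side length. Put $f_{\mathcal Q}=\sum_{Q\in\mathcal Q}f_Q$ and
$$\sigma_n^2=\sum_{i\le n}1_{Q_i}\otimes b_{Q_i}^2.\tag{6.8}$$
Since $\sigma_n=\sigma_{n-1}$ outside $Q_n$, stopping $(\sigma_n)$ is the same as stopping $(1_{Q_n}\sigma_n)$. So §6.1 applies.

Stop at level $\lambda$ and put $h=\sum_{Q\in\mathcal Q}f_Qq_Q$. We have $\|b_Qq_Q\|\le\lambda$. By (6.6), (3.1) and (F3), $\|h\|_2^2\lesssim\lambda^2\nu_\sigma^\flat(\lambda)$.

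For each $k\ge0$, also stop at level $2^{k(L-1)}\lambda$ and form $q^{[2^kA']}$. Let $\hat q$ be the meet of these projections. Consider
$$1_{B(y,t)}\,\phi_t*(f_{\mathcal Q}-h)(y)\,\hat q=\sum_{Q\in\mathcal Q}1_{B(y,t)}\,\phi_t*f_Q(y)\,(1-q_Q)\,\hat q .$$
The terms with $\ell_Q>t$ vanish by (6.2). By (6.2) and (6.7), the others have total norm at most
$$C\sum_{k\ge0}2^{kd}\,2^{-k(d+L)}\,2^{k(L-1)}\lambda\lesssim\lambda.$$
Now (F2) and (6.4) give
$$D_{\mathsf Gf_{\mathcal Q}}(C\lambda)\lesssim\nu_\sigma^\flat(\lambda)+\sum_{k\ge0}2^{kd}\,\nu_\sigma(2^{k(L-1)}\lambda).$$
By (F4) the same holds for $f$, with larger constants. Since $p(L-1)>d$, (2.1) and (6.5) finish the proof. ∎

### 6.4. The bound $\|\mathsf Nf\|_{\Lambda_p}\lesssim\|\mathsf Rf\|_{\Lambda_p}$

**Lemma 6.1.** *Let $X$ be a family of functions $1_Qg$, where each $g$ is an $L_2(\mathcal M)$-valued polynomial of degree less than $L$. Let $X'$ consist of the corresponding operators $1_Q\otimes g(y)$, $y\in Q$. Then $D_{X'}(C\lambda)\le C\nu_X(\lambda)$, where $C=C(d,L)$.*

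*Proof.* We first claim that, if $\tau(e)<\infty$ and $F$ is an $e\mathcal Me$-valued polynomial of degree less than $L$, then
$$\mathcal L_e(F(y))\le\frac1{|Q|}\int_Q\mathcal L_e(F(x))\,dx+C\tau(e)\qquad(y\in Q).\tag{6.9}$$
Treating one variable at a time, we may take $Q=[0,1]$. The function $\mathcal L_e(F(z))$ is at most $L\tau(e)\log^+|z|+O(1)$. Unless it is identically $-\infty$, (D3) and the Riesz–Hadamard representation give
$$\mathcal L_e(F(z))=c+\int\log\frac{|z-\zeta|}{1+|\zeta|}\,d\omega(\zeta),\qquad\omega\ge0,\quad\omega(\mathbb C)\le L\tau(e).$$
Moreover $\log|y-\zeta|\le\int_0^1\log|x-\zeta|\,dx+C$, uniformly in $y\in[0,1]$ and $\zeta\in\mathbb C$. This proves (6.9).

By (F4) we may assume $X$ is finite. Multiplying on the left by a projection of $\mathcal M$ with small complement, and using (F4) again, we may assume all coefficients are bounded.

In each cube choose points $y_1,\dots,y_M$, with $M=M(d,L)$, such that every $g(y)$ with $y\in Q$ is a linear combination of the $g(y_l)$ with uniformly bounded scalar coefficients. List the triples $(Q,g,i)$, $i\le M$, with larger cubes first. Start with the projection $1$.

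At the step $(Q,g,i)$, let $q\in\mathcal M$ be the current value of the projection on $Q$. Write $g(y_i)q=w|g(y_i)q|$, and put
$$e=\chi_{(\lambda,\infty)}(|g(y_i)q|),\qquad v=ew^*.$$
On $Q$, remove from $q$ the join of the right supports of $vg(y_l)q$, $l\le M$. This join dominates $e$ and has trace at most $M\tau(e)$. The new value $q'$ satisfies $\|g(y_i)q'\|\le\lambda$ and $vg(x)q'=0$ for every $x$.

The successive operators $1_Qg$, $1_Q\otimes e$, $1_Q\otimes v$ therefore form a triangular system. By (6.9) for $F=vge$ at $y_i$, Lemma 2.1 applies at level $\lambda/C$. So the complement of the final projection has trace at most $M\nu_X(\lambda/C)$. On the final projection, every member of $X'$ has norm at most $C\lambda$. ∎

For $H>0$ put $\Phi(s)=\min(s^p,Hs^3)$ and $J(X)=\int D_X\,d\Phi$. We have $\Phi(cs)\le\max(c^p,c^3)\Phi(s)$ and $p\Phi(s)\le s\Phi'(s)$. Hence, uniformly in $H$,
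$$J(X+Y)\lesssim J(X)+J(Y),\qquad\int\nu_X\,d\Phi\lesssim J(X).$$
Also $J(\mathsf Nf)<\infty$, by (6.4) and $p<2<3$.

Fix $0<\varepsilon<1/\kappa$. For pairs $(Q,t)$ with $\varepsilon t/2<\ell_Q\le\varepsilon t$, let $g_{Q,t}$ be the Taylor polynomial of degree $L-1$ of $u(\cdot,t)$ at the centre of $Q$.

Let $y\in Q$. By Taylor's formula and the mean value property, $u(y,t)-g_{Q,t}(y)$ is the integral of $u$ against a scalar measure of total variation $O(\varepsilon^L)$. This measure lives within distance $t/4$ of $Q\times\{t\}$, hence on points $(y',t')$ with $Q\subset B(y',t')$. By (F1), both remainder families
$$\{1_Q\otimes(u(y,t)-g_{Q,t}(y)):y\in Q\}\qquad\text{and}\qquad\{1_Q\,(u(\cdot,t)-g_{Q,t})\}$$
therefore satisfy $J\lesssim\varepsilon^{Lp}J(\mathsf Nf)$.

It follows that $J(\{1_Qg_{Q,t}\})\lesssim J(\mathsf Rf)+\varepsilon^{Lp}J(\mathsf Nf)$. By Lemma 6.1 and the first remainder estimate, the same bound holds for $\{1_Q\otimes u(y,t):y\in Q\}$. Since $B(y,t)\subset(5/\varepsilon)Q$, (6.3) gives
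$$J(\mathsf Nf)\le C\varepsilon^{-d}\big(J(\mathsf Rf)+\varepsilon^{Lp}J(\mathsf Nf)\big).$$
As $Lp>d$, we can absorb the last term by choosing $\varepsilon$ small, independently of $H$. Let $H\to\infty$. ∎

### 6.5. Atoms

Let $p\le1$, and let $a$ be an atom with projection $e$. Then $S(a)(x)$ is supported by $e$, so
$$\|S(a)(x)\|_{L_p(\mathcal M)}\le\tau(e)^{1/p-1/2}\|S(a)(x)\|_{L_2(\mathcal M)}.$$
The right side is the area function of $\tau(e)^{1/p-1/2}a$, which is a classical $(p,2)$-atom with values in the Hilbert space $L_2(\mathcal M)$. The classical estimate gives $\|S(a)\|_p\lesssim1$. Since $\|S(\cdot)\|_p^p$ is subadditive, one inequality follows.

For the other we follow the tent space method [CMS]. Apply Lemma 3.1 to (6.8). Each $\pi_k^j$ has the form $1_{Q_k}\otimes\pi_{Q_k}^j$. Each $\delta_n^j$ has a constant value $\delta_{Q_n}^j$ on $Q_n$. By (3.2), $\delta_Q^j\le\sum_{R\supseteq Q}\pi_R^j$. For $R\in\mathcal Q$ put
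$$f_{j,R}=\sum_{Q\in\mathcal Q,\ Q\subseteq R}f_Q\,\delta_Q^j\,\pi_R^j .$$
This is a multiple of an atom for $(AR,\pi_R^j)$. By (6.6) and Lemma 3.1,
$$f_{\mathcal Q}=\sum_j\sum_Rf_{j,R}\ \text{ in }L_2,\qquad\sum_R\|f_{j,R}\|_2^2\lesssim4^jm_j,\qquad\sum_R|R|\tau(\pi_R^j)=m_j .$$
As in (3.3), the coefficients satisfy $\sum\lambda_{j,R}^p\lesssim\|\sigma_{\mathcal Q}\|_p^p$, where $\sigma_{\mathcal Q}^2=\sum_{Q\in\mathcal Q}1_Q\otimes b_Q^2$.

By dominated convergence, we can partition all dyadic cubes into finite sets $\mathcal Q_i$ with $\sum_i\|\sigma_{\mathcal Q_i}\|_p^p\le2\|\sigma\|_p^p$. This expresses $f$ as an iterated $L_2$ sum of atoms, with the required coefficient bound. By Fatou's lemma, $\|S(\cdot)\|_p$ is lower semicontinuous on $L_2$. Together with subadditivity, this shows that the series converges unconditionally to $f$ for $\|S(\cdot)\|_p$. Theorem D is proved. ∎

## 7. Sharpness

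The examples are random matrices with the trace $\mathbb E\otimes\operatorname{Tr}$. We write $E_{1k}$ for matrix units and $\varepsilon_k$ for independent signs. All the $x_n$ are rows, so for any matrix projection $e$,
$$\max_{n\le N}\|x_ne\|^2\ge\operatorname{Tr}\Big(e\,\frac1N\sum_{n\le N}|x_n|^2\Big).\tag{7.1}$$

**1. Theorem A(i) fails for $p\ge2$, even for dyadic filtrations.** Let $dx_n=\varepsilon_nE_{1n}$ for $n\le N$. Then $\|S(x)\|_p=N^{1/p}$ and $\|x_N\|_p=N^{1/2}$, which settles $p>2$.

The summation matrix has singular values comparable to $N/k$. So the average in (7.1) has eigenvalues comparable to $N/k^2$. Hence $\mu_t(x)^2\gtrsim N/t$ for $1\le t\le N/4$, and $\|x\|_{\Lambda_2}^2\gtrsim N\log N$.

**2. Theorem A(i) fails at $p=1$.** Put
$$\gamma_n=\sum_{k=1}^{N-1}k^{-3/2}\exp(2\pi ikn/N)\,E_{1k}.$$
Let $\xi_1,\dots,\xi_N$ be independent, equal to $1$ with probability $1-1/N$ and to $1-N$ otherwise. Set $dx_n=\xi_n(\gamma_n-\gamma_{n-1})$. Then $\|S(x)\|_1\le\sum\|dx_n\|_1\lesssim\sqrt{\log N}$.

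With probability at least $\frac14$, all $\xi_n$ equal $1$. On that event $x_n=\gamma_n-\gamma_0$, and the average in (7.1) dominates $\operatorname{diag}(k^{-3})_{k<N}$. Thus $\mu_t(x)\gtrsim1/t$ for $1\le t\le N/16$, and $\|x\|_{\Lambda_1}\gtrsim\log N$.

**3. For $0<p<2$ there need not be a majorant with $|x_n|^2\le a^2$ and $\|a\|_p\lesssim\|S(x)\|_p$.** Index the columns by the points $\theta=i2^{-j}\in(0,1)$, with $i$ odd and $j\le J$. Put $c_\theta=2^{-j/p}$ and
$$x_t=\sum_{\theta\le t}\varepsilon_\theta c_\theta E_{1\theta}.$$
This is a finite dyadic martingale with $\|S(x)\|_p^p=J/2$.

The matrix $b=(\int_0^1|x_t|^2dt)^{1/2}$ has the singular values of the map $\alpha\mapsto\sum\alpha_\theta c_\theta1_{[\theta,1]}$ from $\ell_2$ to $L_2[0,1]$. Restricting to one generation shows that its $2^{j-1}$-th singular value is at least $\frac12\,2^{-j/r}$, where $1/r=1/p+1/2$.

Suppose $|x_t|^2\le a^2$ for all $t$; we may take $a$ invertible. Then $\operatorname{Tr}|ba^{-1}|^2\le1$ at every sample point. Hölder's inequality gives $\|a\|_p\ge\|b\|_r\gtrsim J^{1/p+1/2}$.

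This confirms the failure of the one-sided endpoint estimate conjectured in [HJP]. At $p=1$, it shows that $z$ cannot be omitted from Theorem B(ii).
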